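\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\rea}{{\rm Re}\,}
\newcommand{\ima}{{\rm Im}\,}
\newcommand{\card}{{\rm card}\,}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{theorem}[Thm]{Theorem}
\newtheorem{lemma}[Thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\begin{document}
\sloppy

\title[The critical density of irregular Gabor frames]{The critical density of irregular Gabor frames:\\ a gap between 1 and 5}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa(g)$ be the least number such that the Gabor system $\G(g,S)$ is a frame in $L^2(\R)$ for every separated set $S\subset\R^2$ of lower Beurling density greater than $\kappa(g)$. For Gaussians, $\kappa(g)=1$ by the theorem of Lyubarskii, Seip and Wallst\'en. We prove that $\kappa(g)\ge5$ for every other window in the Feichtinger algebra, and that $\kappa(g)=5$ for the first Hermite function. We also show that $\kappa(g)\le 4n+1$ for a Gaussian multiplied by a polynomial of degree $n$, whereas $\kappa(g)=\infty$ unless both $g$ and $\hat g$ decay faster than exponentially.
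\end{abstract}

\maketitle

\section{Introduction and main results}

For a window $g\in L^2(\R)$, $g\ne0$, and a discrete set $S\subset\R^2$, the {\it Gabor system} $\G(g,S)$ consists of the functions
$$
M_yT_xg(t)=e^{2\pi iyt}g(t-x),\qquad (x,y)\in S.
$$
It is a {\it frame} in $L^2(\R)$ if the short-time Fourier transform $V_gf(x,y)=(f,M_yT_xg)$ satisfies
$$
A\|f\|^2\le\sum_{z\in S}|V_gf(z)|^2\le B\|f\|^2,\qquad f\in L^2(\R),
$$
with some $A,B>0$. Our general reference is \cite{gr01}. We consider separated sets $S$ and measure their size by the lower Beurling density
$$
D^-(S)=\liminf_{r\to\infty}\inf_{z\in\R^2}\frac{\card(S\cap B_r(z))}{\pi r^2}.
$$
Every frame satisfies $D^-(S)\ge1$. For {\it Gaussians}, by which we mean the functions $e^{-at^2+bt+c}$ with $a,b,c\in\co$, $\rea a>0$, the density decides the matter. This is due to Lyubarskii \cite{lyu}, Seip \cite{seip}, and Seip and Wallst\'en \cite{sw}.

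\begin{mainthm}\label{thmA}
If $g$ is a Gaussian and $S$ is separated, then $\G(g,S)$ is a frame exactly when $D^-(S)>1$.
\end{mainthm}

Much work has gone into extending this theorem to other windows, nearly always for sets with some arithmetic structure. Continuous integrable totally positive functions generate frames over all rectangular lattices of density greater than one \cite{dglst}. The same criterion holds on the sets $\Lambda\times\alpha\Z$ for totally positive functions of Gaussian type \cite{grs} and for the functions $(e^{at}+e^{-bt})^{-1}$ of hyperbolic secant type \cite{bb}. The Hermite function $h_n$ generates a frame over every lattice of density greater than $n+1$ \cite{gl}. The rectangular lattices giving a frame with $h_1$ were recently determined in \cite{fp}; see \cite{lem} for other polynomial multiples of a Gaussian.

For general sets and well localized windows, it is enough that all holes in $S$ be small \cite{fg}. This is quite different from a density condition, which allows large holes to be compensated by clusters of points elsewhere. Baranov and Belov \cite{bb} conjectured that Theorem \ref{thmA} holds for windows of secant type, and Gagnaire \cite{gag} obtained frames for them over product sets with small gaps. To our knowledge, however, no density condition has been shown to suffice on all separated sets for any non-Gaussian window.

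We therefore introduce the {\it critical density}
$$
\kappa(g)=\sup\{D^-(S):\ S\text{ is separated and }\G(g,S)\text{ is not a frame}\}\in[1,\infty],
$$
and ask when it is finite and how small it can be. Our first result is a density theorem for a class of windows containing all Hermite functions.

\begin{theorem}\label{main1}
Let $g$ be the product of a Gaussian and a polynomial of degree $n$. If $S$ is separated and $D^-(S)>4n+1$, then $\G(g,S)$ is a frame.

For $g(t)=te^{-\pi t^2}$ this is sharp\textup: there is a separated periodic set $S$ of density $5$ such that $\G(g,S)$ is not a frame.
\end{theorem}

Linear growth in $n$ is unavoidable, since $\kappa(h_n)\ge 2n-1$ (see Section \ref{red}). The main result says that the constant $5$ is universal. Let $M^1$ be the Feichtinger algebra, the standard class of windows for irregular Gabor frames. It contains the Schwartz class $\Sch$.

\begin{theorem}\label{main2}
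If a window $g\in M^1$ is not a Gaussian, then $\kappa(g)\ge5$.
\end{theorem}

Thus Theorem \ref{thmA} characterizes the Gaussians in $M^1$, and the two smallest values of $\kappa$ on $M^1$ are exactly $1$ and $5$. For most windows no density is sufficient.

\begin{theorem}\label{main3}
If $g\in M^1$ and $\kappa(g)<\infty$, then $|g(t)|+|\hat g(t)|\le Ce^{-|t|^{1+\alpha}}$ for some $C,\alpha>0$.
\end{theorem}

In particular, the conjecture in \cite{bb} fails, and it fails with any other constant in place of $1$.

Two known results are basic for the proofs. Let $\phi=h_0=2^{1/4}e^{-\pi t^2}$. The spaces $M^1$ and $M^\infty$ consist of the tempered distributions $f$ with $V_\phi f\in L^1(\R^2)$ and $V_\phi f\in L^\infty(\R^2)$, respectively. The following criterion of Beurling's type is due to Gr\"ochenig, Ortega-Cerd\`a and Romero \cite[Theorem 5.1]{gor}.

\begin{mainthm}\label{thmB}
Let $g\in M^1$ and let $S$ be separated. Then $\G(g,S)$ fails to be a frame if and only if there is $f\in M^\infty$, $f\ne0$, such that $V_gf$ vanishes on a weak limit of translates of $S$.
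\end{mainthm}

Such a weak limit is separated and has lower density at least $D^-(S)$. Hence
\begin{equation}\label{zer}
\kappa(g)=\sup\{D^-(S):\ S\text{ is separated},\ V_gf|_S=0\text{ for some }f\in M^\infty\setminus\{0\}\}.
\end{equation}

\begin{mainthm}\label{thmC}
A polynomial of degree $N$ in $z$ and of degree $n$ in $\bar z$, $1\le n<N$, whose zero set in $\co$ is finite, has at most $(4n+1)N$ distinct zeros.
\end{mainthm}

For $n=1$ this is the theorem of Khavinson and Neumann \cite{kn} on the equation $r(z)=\bar z$ with rational $r$, known from gravitational lensing. Only this case is needed for the equality $\kappa(h_1)=5$. The general case, with the bound $(4n+1)N-5n$, is proved in a recent preprint of Lundberg, Rosen and Zhang \cite{lrz}.

To prove Theorem \ref{main1} we pass from polynomials to entire functions of Fock growth. The difficulty is that zeros of polyanalytic functions can disappear under small perturbations. A doubly periodic prototype of the result is the theorem of Lin and Wang \cite{lw} (see also \cite{be}) that the Green function of a flat torus has at most five critical points.

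The lower bounds rest on the fact that stable zeros of $V_gf$ can be transferred between $g$ and its shifts by {\it imaginary} time-frequency vectors. We combine this with a weighted form of a computation of Haimi, Koliander and Romero \cite{hkr}, who showed that the expected density of zeros of $V_gf$, for white noise $f$, is smallest exactly for Gaussian windows. The outcome is a Monge--Amp\`ere inequality which gives Theorem \ref{main3}. The expected density has no gap above $1$, so Theorem \ref{main2} requires a further, deterministic construction.

We do not treat windows outside $M^1$, and we leave the following questions open.
\medskip
\\
{\bf Problem.} {\it Find $\kappa(h_n)$ for $n\ge2$. Is every window with $\kappa(g)=5$ the product of a Gaussian and a linear function?}
\medskip
\\
\textbf{Notations.} The relation $U\lesssim V$ means that $U\le CV$ with a constant $C$. We identify $\R^2$ with $\co$, denote open discs by $B_r(z)$, and put $B_r=B_r(0)$. The {\it index} of an isolated zero of a continuous complex function is its winding number along a small circle about that zero.

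We use the following standard facts \cite{gr01}. A function $g\in M^1$ is continuous and satisfies $\sum_k\max_{[k,k+1]}|g|<\infty$. For $f\in M^\infty$ the function $V_gf$ is continuous, and $|V_gf|\lesssim\|f\|_{M^\infty}\|g\|_{M^1}$. A sum of point masses $\sum c_j\delta_{t_j}$ with bounded $c_j$ and separated $t_j$ lies in $M^\infty$. Time-frequency shifts, dilations, multiplications by $e^{ict^2}$, $c\in\R$, and the fractional Fourier transforms $\ff_\theta:h_n\mapsto e^{in\theta}h_n$ preserve $\Sch$, $M^1$ and $M^\infty$. They act on the time-frequency plane by area preserving affine maps ($\ff_\theta$ by a rotation), and so they preserve $\kappa$.

\section{Zeros of polyanalytic functions}

In this section we prove Theorem \ref{main1}. By Theorem \ref{thmA} and the symmetries just listed, we may assume that $n\ge1$ and that $g$ is a linear combination of $h_0,\dots,h_n$. The Bargmann transform $f\mapsto F$ maps $M^\infty$ onto the space of entire functions with $|F(z)|\lesssim e^{\pi|z|^2/2}$, and for $z=x+iy$ one has \cite{gl}
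$$
V_{h_k}f(x,-y)=(\pi^kk!)^{-1/2}e^{\pi ixy-\pi|z|^2/2}(\partial_z-\pi\bar z)^kF(z).
$$
Hence, up to a reflection, $V_gf$ has the same zeros as $H(z,\bar z)$, where
$$
H(z,w)=P(\pi^{-1}\partial_z-w)F(z)
$$
and $P$ is a monic polynomial of degree $n$. Fix $F\not\equiv0$ and a set $S$ of zeros of $H(z,\bar z)$ whose mutual distances are at least $3d$, $0<d\le1$. By \eqref{zer}, we have to show that $D^-(S)\le4n+1$.

\subsection{Curves of zeros}
Statements of the following kind are familiar in the theory of polyanalytic functions, cf.\ \cite{balk}.

\begin{lemma}\label{curve}
Let $G(z,w)\not\equiv0$ be an entire function which is a polynomial of degree at most $n$ in $w$. Then the set $\{z\in B_L:G(z,\bar z)=0\}$ has length at most $2\pi nL$.
\end{lemma}

\begin{proof}
The curve $\{G=0\}$ has at most countably many irreducible components. We need only consider those components $X$ which contain uncountably many points $(z,\bar z)$. Such an $X$ is not a line $z={\rm const}$, and it coincides with its image under $(z,w)\mapsto(\bar w,\bar z)$. Let $k$ be the number of sheets of $X$ over the $z$-plane. The sum of these numbers over all $X$ is at most $n$.

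By symmetry, the coordinate $w$ takes each value at most $k$ times on $X$, and takes some value $w_0$ exactly $k$ times. Since $w$ is an open map on $X$, the preimage of a small neighbourhood of $w_0$ is bounded. The elementary symmetric functions of the $k$ branches of $1/(w(z)-w_0)$ are therefore meromorphic in $\co$ and bounded near infinity, hence rational. So $X$ is algebraic, of degree $k$ in each variable.

Apart from a countable set, the zeros of $G(z,\bar z)$ thus lie on a real algebraic curve of degree at most $2n$. Crofton's formula gives the estimate.
\end{proof}

\subsection{Approximation by polynomials}
Let $\nu$ be the counting measure of the zeros of $F$. By Jensen's formula,
\begin{equation}\label{jen}
\nu(B_R)\lesssim R^2\quad(R\ge1),\qquad \liminf_{R\to\infty}\frac{\nu(B_R)}{\pi R^2}\le1.
\end{equation}
Fix $0<\rho<1$. In $B_R$ write $F=p_Re^{\pi u}$, where $p_R$ is the monic polynomial with the same zeros as $F$ in $B_R$. By Hadamard's theorem, $\pi u'''(z)=2\int_{|a|\ge R}(z-a)^{-3}d\nu(a)$, which is $O(1/R)$ in $B_{\rho R}$. So the Taylor polynomial $u_R$ of $u$ of order $[R]$ differs from $u$ by $O(R^2\rho^R)$ in $B_{\rho^2R}$. After a negligible change we may assume that $\deg u_R=[R]$. Put $F_R=p_Re^{\pi u_R}$. Then
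\begin{equation}\label{appr}
\sup_{B_{\rho^2R}}|F_R/F-1|\to0,\qquad R\to\infty.
\end{equation}
The function
$$
H_R(z,w)=e^{-\pi u_R}P(\pi^{-1}\partial_z-w)F_R=P(\pi^{-1}\partial_z+u_R'-w)p_R
$$
is a polynomial of degree $n$ in $w$ and of degree $N_R=\nu(B_R)+n([R]-1)$ in $z$.

Fix a large number $M$. Let $S_R$ be the set of those $s\in S\cap B_{\rho^3R}$ for which $\nu(B_t(s))\le Mt^2$ for all $t\ge1$. By \eqref{jen} this inequality can fail only when $t\le R$. Since $S$ is separated, Vitali's covering lemma gives
\begin{equation}\label{vit}
\card\big((S\cap B_{\rho^3R})\setminus S_R\big)\lesssim\nu(B_{2R})/M\lesssim R^2/M.
\end{equation}

\begin{lemma}\label{comp}
Let $R_j\to\infty$ and $s_j\in S_{R_j}$. After multiplication by zero-free entire functions of $z$, a subsequence of $H_{R_j}(s_j+z,\bar s_j+w)$ converges locally uniformly in $\co^2$ to a function $G$ as in Lemma \ref{curve}, with $G(0,0)=0$.
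\end{lemma}

\begin{proof}
Write $F(s_j+z)=e^{\pi q_j(z)}\Pi_j(z)$, where $q_j$ is a polynomial of degree at most $2$,
$$
\Pi_j(z)=\prod_{|a|<1}(z-a)\prod_{|a|\ge1}\Big(1-\frac za\Big)e^{z/a+z^2/(2a^2)},
$$
and $a$ runs over the zeros of $F(s_j+\cdot)$. By the definition of $S_R$, a subsequence of $\Pi_j$ converges locally uniformly to some $\Pi\not\equiv0$. By \eqref{appr}, the functions $\widetilde\Pi_j=e^{-\pi q_j}F_{R_j}(s_j+\cdot)$ have the same limit. Write $q_j'(z)-\bar s_j=\alpha_j+\beta_jz$ and put
$$
\mathcal L_j=(1+|\alpha_j|+|\beta_j|)^{-n}P(\pi^{-1}\partial_z+\alpha_j+\beta_jz-w).
$$
Up to zero-free factors, $\mathcal L_j\Pi_j$ and $\mathcal L_j\widetilde\Pi_j$ are the values of $H$ and $H_{R_j}$ at $(s_j+z,\bar s_j+w)$.

Along a subsequence the coefficients of $\mathcal L_j$ converge. Then both functions have the same limit $G$, and $G(0,0)=0$ because $H(s_j,\bar s_j)=0$. If $(\alpha_j,\beta_j)$ stays bounded, the coefficient of $w^n$ in $G$ is a nonzero multiple of $\Pi$. Otherwise $G=(\alpha+\beta z)^n\Pi$ with $|\alpha|+|\beta|=1$. In both cases $G\not\equiv0$.
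\end{proof}

\subsection{Proof of Theorem \ref{main1}}
We count the zeros of $H_R(z,\bar z+c)$ and average over small $c\in\co$. Let $X_R=\{H_R=0\}\subset\co^2$. For $\eta>0$ and $s\in S$ put
$$
K_s=\{(z,w):\ |z-s|\le d,\ |w-\bar z|\le\eta\}.
$$
Call $s$ {\it flat} if $X_R\cap K_s$ contains a continuum whose projection to the $z$-plane has diameter at least $d/2$.

\smallskip
{\it Step 1: there are few flat points.} Fix $L>1$. We claim that there is $\eta>0$ such that, for all large $R$ and all $s\in S_R$, the disc $B_L(s)$ contains at most $8\pi nL/d$ flat points. Otherwise take counterexamples with $\eta_j\to0$, $R_j\to\infty$, apply Lemma \ref{comp}, and pass to Hausdorff limits of the continua. Then $G(z,\bar z)$ vanishes on more than $8\pi nL/d$ disjoint continua of diameter at least $d/2$ in $B_{2L}$, contrary to Lemma \ref{curve}.

Fix this $\eta$. The set $S_R$ is covered by $O(R^2/L^2)$ discs $B_L(s)$, $s\in S_R$, so it contains $O(R^2/L)$ flat points.

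\smallskip
{\it Step 2: every other point contributes at least one zero on average.} By Lemma \ref{comp} and Hurwitz's theorem, there are numbers $\eps_R\to0$ such that for each $s\in S_R$ some point $(z_s,w_s)\in X_R$ lies within $\eps_R$ of $(s,\bar s)$. Put $c_s=w_s-\bar z_s$, so that $|c_s|\le2\eps_R$. Let $m_s(c)$ be the number of zeros of $H_R(z,\bar z+c)$ in the disc $|z-s|\le d$.

Suppose that $s$ is not flat and $R$ is large. For all but finitely many $\theta\in[0,\pi)$, the leading homogeneous part of $H_R$ does not vanish identically on the kernel of the linear form $Z=e^{-i\theta}w+e^{i\theta}z$. In linear coordinates $(Z,Z')$ the polynomial $H_R$ is then monic in $Z'$, up to a constant. Its roots can be followed continuously along a line in the $Z$-plane. We obtain a path in $X_R$, parametrized by $t\in\R$, which passes through $(z_s,w_s)$ at $t=0$ and on which $Z=Z(z_s,w_s)+t$. Since
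$$
\ima\big(e^{-i\theta}(w-\bar z)\big)=\ima Z,
$$
the value $w-\bar z$ stays on the line $c_s+e^{i\theta}\R$ along this path.

The halves $t>0$ and $t<0$ of the path are disjoint, and each of them leaves $K_s$. As $s$ is not flat, each first meets $\partial K_s$ at a point where $|w-\bar z|=\eta$. Therefore
$$
m_s(c_s+re^{i\theta})+m_s(c_s-re^{i\theta})\ge2,\qquad 0<r<\eta-2\eps_R.
$$
Integrating in polar coordinates, we see that the area integral of $m_s$ over $B_\eta$ is at least $\pi(\eta-2\eps_R)^2$.

\smallskip
{\it Step 3: summation.} The algebraic set $X_R$ has real dimension $2$, so the map $w-\bar z$ has finite fibres on it over almost all $c$. For these $c$, Theorem \ref{thmC} gives $\sum_sm_s(c)\le(4n+1)N_R$. Combining this with \eqref{vit} and Steps 1 and 2, we get
$$
\card(S\cap B_{\rho^3R})\le(4n+1+o(1))N_R+CR^2(M^{-1}+L^{-1}),
$$
where $C$ does not depend on $M$ and $L$. Now use \eqref{jen}, and then let $M,L\to\infty$ and $\rho\to1$. This gives $D^-(S)\le4n+1$.

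\smallskip
{\it Sharpness.} Let $F$ be the Weierstrass $\sigma$-function of the triangular lattice of density one. The function $|F(z)|e^{-\pi|z|^2/2}$ is periodic with respect to the lattice and invariant under the rotation by $\pi/3$. By symmetry, its gradient vanishes at the centres of the triangles and at the midpoints of their sides. These points have density $2+3=5$, and $F'=\pi\bar zF$ at each of them. By Theorem \ref{thmB}, their mirror images do not give a frame with the window $h_1$. \qed

\section{Reduction to Schwartz windows}\label{red}

Let $g\in M^1$, and let $f=\sum c_j\delta_{t_j}$ be a $P$-periodic measure with finitely many atoms per period. We say that the atom $t_j$ {\it dominates} at $x$ if
$$
|c_jg(t_j-x)|>\sum_{i\ne j}|c_ig(t_i-x)|.
$$
We assume that $|g(t^*)|>\sum_{k\ne0}|g(t^*+kP)|$ for some $t^*$. This holds for all large $P$.

\begin{lemma}\label{dom}
If $x_1<\dots<x_m<x_1+P$ and an atom $s_i$ dominates at $x_i$ for each $i$, then $\kappa(g)\ge P^{-1}\sum_{i<m}|s_{i+1}-s_i|$.
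\end{lemma}

\begin{proof}
The hypotheses are stable under small changes of $P$ and of the atoms. So we may assume that these lie in $N^{-1}\Z$ with $N$ large. Then $V_gf$ is $N$-periodic in $y$, and its zeros are periodic with respect to $\Gamma=P\Z\times N\Z$. If there are infinitely many zeros modulo $\Gamma$, then $\kappa(g)=\infty$ by \eqref{zer}. Suppose there are finitely many. The winding number of $V_gf(x_i,\cdot)$ on $[0,N]$ is $-Ns_i$. Hence the absolute values of the indices of the zeros modulo $\Gamma$ add up to at least $N\sum|s_{i+1}-s_i|$.

It remains to split the multiple zeros, which we do by a device going back to Rad\'o. For each zero $(x,y)$ take $t\in N^{-1}\Z$ nearest to $x+t^*$. The transform of $\sum_k\delta_{t+kP}$ does not vanish at $(x,y)$. So for a generic linear combination $f_1$ of these measures, $V_gf_1$ has no common zeros with $V_gf$. Near a zero of index $l\ne0$ we can write $V_gf/V_gf_1=U^{|l|}$, where $U$ is continuous and has index $\pm1$. The values of $U$ cover a neighbourhood of $0$. Hence for small $\eps>0$ the function $V_g(f-\eps f_1)$ has at least $|l|$ distinct zeros nearby. Since $\Gamma$ has covolume $NP$, the lemma follows from \eqref{zer}.
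\end{proof}

As an example, let $g=h_n$ and $f=\sum\delta_{kP}$ with large $P$. For fixed $x$ with $h_n(x)\ne0$, the atom $0$ dominates at $x$ and the atom $P$ dominates at $x+P$. At a zero $x\ne0$ of $h_n$ the atom $P\,{\rm sign}\,x$ dominates. Therefore $\kappa(h_n)\ge2n-1$.

We will use twice the inequality
\begin{equation}\label{aver}
\sum_{k\ne0}\int_{P_0}^{2P_0}\psi(kP)\,dP\le2\int_{|t|\ge P_0}\psi(t)\,dt,\qquad\psi\ge0,
\end{equation}
which holds because $\sum_{x/2\le k\le x}1/k\le2$ for $x>0$.

\begin{lemma}\label{schw}
If $g\in M^1$ and $\kappa(g)<\infty$, then $g\in\Sch$.
\end{lemma}

\begin{proof}
We may assume that $|g(0)|=1$. It is enough to show that $\tau(T)=\int_{|t|>T}|g|$ decays faster than every power of $T$. Indeed, the same then applies to $\hat g$. Since both functions are bounded, we get $t^kg,\,t^k\hat g\in L^2$ for all $k$, that is, $g\in\Sch$.

Suppose that $\gamma=\liminf_{T\to\infty}\log(1/\tau(T))/\log T<\infty$. Then $\tau(T/2)\le T^{-\gamma+o(1)}$, while $\tau(T)-\tau(2T)\ge T^{-\gamma-o(1)}$ along a sequence $T\to\infty$. Only $O(\log T)$ dyadic levels of $|g|$ are needed to account for half of the latter integral. So, after replacing $g(t)$ by $g(-t)$ if necessary, we find $\eta>0$ and $E\subset[T,2T]$ such that
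\begin{equation}\label{lev}
\eta\le|g|\le2\eta\ \text{ on }E,\qquad\tau(T/2)\le T^{o(1)}\eta|E|.
\end{equation}

We construct $f$ at random. Put $X=-E$ if $|E|\ge T^{0.7}$ (Case I), and $X=[0,T/2]$ otherwise (Case II). Let $m=[T^{0.2}]$. Choose independently a period $P$ uniformly in $[T^{1.1},2T^{1.1}]$, points $x_1,\dots,x_m$ uniformly in $X$, and a colour for each point, red or blue with equal probability. Put a {\it red atom} of mass $4\eta$ at each red point. In Case I put one {\it blue atom} of mass $1$ at $0$. In Case II fix $t_0\in E$ and put a blue atom of mass $1$ at $x_i+t_0$ for each blue point $x_i$. Let $f$ be the $P$-periodization of this measure.

Consider the terms $|c_jg(t_j-x_i)|$ at a point $x_i$. If $x_i$ is red, its own atom contributes $4\eta$. A contribution between $\eta$ and $2\eta$ comes from the atom at $0$ in Case I, and from the atom at $x_i+t_0$ in Case II if $x_i$ is blue. By \eqref{aver} and \eqref{lev}, the expected contributions of the remaining atoms are at most a constant times
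\begin{itemize}
\item $\eta m/|X|+\eta mT^{-1.1}$ for the other red atoms and the periodic copies of all red atoms;
\item $T^{-1.1}\tau(T/2)\le\eta T^{-0.1+o(1)}$ for the copies of the blue atom in Case I;
\item $mT^{-1}\tau(T/2)\le\eta T^{-0.1+o(1)}$ for the other blue atoms and the copies of all blue atoms in Case II.
\end{itemize}
All of these are $o(\eta)$. So with probability $1-o(1)$ the point $x_i$ is {\it good}, meaning that one of the original atoms of its own colour dominates there.

Arrange the points in increasing order. The expected number of adjacent pairs of different colours is $(m-1)/2$, and the expected number of points which are not good is $o(m)$. Hence some realization has at least $m/3$ adjacent pairs of good points of different colours. The red atoms are at distance at least $T/2$ from the blue ones. Lemma \ref{dom}, applied to the good points, gives $\kappa(g)\gtrsim mT/P\gtrsim T^{0.1}$, a contradiction.
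\end{proof}

\section{Stable zeros and imaginary shifts}

Let $g\in\Sch$. We call $S$ a {\it stable zero set} for $g$ if there are $f\in M^\infty$ and $d,\eps>0$ with the following properties: the points of $S$ are at least $3d$ apart, and on each circle $|z-s|=d$, $s\in S$, the function $V_gf$ has modulus at least $\eps$ and nonzero winding number. Let $\kappa_*(g)$ be the supremum of $D^-(S)$ over such sets.

Each of the circles encloses a zero of $V_gf$, so $\kappa_*(g)\le\kappa(g)$. The quantity $\kappa_*$ is preserved by time-frequency shifts and by $\ff_\theta$. If $V_gf$ is periodic with respect to a lattice up to continuous unimodular factors, then any finite union of orbits of isolated zeros of nonzero index is a stable zero set.

\subsection{Imaginary shifts}
For $u\in\R^2$ consider the selfadjoint operator $A_u=u_1t+\frac{u_2}{2\pi i}\frac d{dt}$. Let $\Omega=\Omega(g)$ be the set of those $u$ for which $g$ lies in the domain of $e^{A_u}$, and put $g_u=e^{A_u}g$. Thus $g_{(b,0)}=e^{bt}g$, and $g_{(0,-2\pi a)}(t)=g(t+ia)$ when $g$ is entire and decays rapidly in horizontal strips. Conjugation by $\ff_\theta$ rotates $u$. We have
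\begin{gather}
\|g_u\|^2=e^{-|u|^2/2\pi}\int_{\R^2}e^{2u\cdot z}|V_\phi g(z)|^2dz,\label{lap}\\
|V_\phi g_u(z)|=e^{u\cdot z+|u|^2/4\pi}\,|V_\phi g(z+u/2\pi)|,\qquad u\in\Omega,\label{shift}
\end{gather}
and the integral in \eqref{lap} diverges for $u\notin\Omega$. For $u=(b,0)$ this follows from Plancherel's theorem and the identity $e^{bt}\phi(t-x)=e^{bx+b^2/4\pi}\phi(t-x-b/2\pi)$. The general case follows by rotation. Consequently $\Omega$ is convex, and $g_u\in\Sch$ for $u\in{\rm int}\,\Omega$.

\begin{lemma}\label{trans}
If $s>0$ and $u,-su\in{\rm int}\,\Omega$, then $\kappa_*(g)\ge\frac s{1+s}\,\kappa_*(g_u)$.
\end{lemma}

\begin{proof}
We may assume that $u=(b,0)$, $b>0$. Let $S$ be a stable zero set for $g_u$, with the corresponding $f\in M^\infty$. For large $P$ take a smooth function $\chi$ supported in $(0,P)$, equal to $1$ on $[1,P-1]$, with all derivatives bounded independently of $P$. Let $\rho$ be the $P$-periodization of $e^{bt}\chi(t)$. Then $\rho f\in M^\infty$. For $x=kP+\xi$, $k\in\Z$, we have
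$$
e^{-b\xi}\,V_g(\rho f)(x,y)=V_{g^\xi}f(x,y),\qquad\text{where }\ g^\xi(t)=e^{-b\xi}\rho(t+\xi)g(t).
$$

Let $P/(1+s)\le\xi\le P-\sqrt P$. The function $e^{-b\xi}\rho(t+\xi)$ and each of its derivatives are $O(e^{bt})$ for $t\ge-\xi$. For $t\le-\xi$ they are $O(e^{-sbt})$, because $P-\xi\le s\xi\le-st$. Hence the functions $g^\xi$ form a bounded set in $\Sch$. Moreover, $g^\xi=g_u$ on $[1-\xi,P-1-\xi]$. So $g^\xi\to g_u$ in $\Sch$ as $P\to\infty$, uniformly in $\xi$, and therefore $V_{g^\xi}f\to V_{g_u}f$ uniformly.

For large $P$, the points of $S$ whose circles lie in the strips $P/(1+s)\le x-kP\le P-\sqrt P$ thus form a stable zero set for $g$. Its lower density is at least $\frac s{1+s}D^-(S)-o(1)$.
\end{proof}

\subsection{Zeros produced by noise}
Let $\mu$ be a positive step function with an integer period $P$. Define a quadratic form on $\R^2$ by
$$
Q_x(v)=\min_{\gamma\in\co}\frac{\int|A_vg-\gamma g|^2\,\mu(t+x)\,dt}{\int|g|^2\,\mu(t+x)\,dt}.
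$$
The next lemma is a weighted and periodized variant of the computation in \cite{hkr}.

\begin{lemma}\label{rice}
We have $\displaystyle\kappa_*(g)\ge\frac{2\pi}P\int_0^P\sqrt{\det Q_x}\,dx$.
\end{lemma}

\begin{proof}
Take $PN^2$ independent standard complex Gaussian variables and extend them to a periodic sequence $(\xi_k)$. Put
$$
f=N^{-1/2}\sum_k\mu(k/N)^{1/2}\xi_k\delta_{k/N},\qquad X_h=\overline{V_hf}\quad(h\in\Sch).
$$
Then $X_g$ is periodic with respect to $PN\Z\times N\Z$ up to unimodular factors. As $N\to\infty$,
$$
\E\,X_h(x,y)\overline{X_{\tilde h}(x,y)}\to\int h(t)\overline{\tilde h(t)}\,\mu(t+x)\,dt
$$
uniformly in $(x,y)$. Indeed, the diagonal terms form a Riemann sum, and the other terms involve values of $h$ and $\tilde h$ at points a nonzero multiple of $PN$ apart.

At a zero of $X_g$, the modulus of its Jacobian is $4\pi^2|\ima(X_{A_{(1,0)}g}\overline{X_{A_{(0,1)}g}})|$. Almost surely all zeros are nondegenerate, and the Kac--Rice formula gives their intensity \cite[Theorem 6.2, Proposition 6.5]{aw}. It equals the conditional expectation of this modulus given $X_g=0$, divided by $\pi\E|X_g|^2$. So the intensity converges uniformly to $4\pi\E|\ima(Y_1\overline{Y_2})|$, where $(Y_1,Y_2)$ is a circular complex Gaussian vector with a covariance matrix $\Gamma$ such that $\rea\Gamma$ is the matrix of $Q_x$.

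Diagonalization shows that $\ima(Y_1\overline{Y_2})$ is distributed as $\lambda_1e_1-\lambda_2e_2$. Here $e_1,e_2$ are independent standard exponential variables, $\lambda_1,\lambda_2\ge0$, $4\lambda_1\lambda_2=\det\Gamma$, and $|\lambda_1-\lambda_2|=|\ima\Gamma_{12}|$. Hence $(\lambda_1+\lambda_2)^2=\det Q_x$, and
$$
\E|\lambda_1e_1-\lambda_2e_2|=\frac{\lambda_1^2+\lambda_2^2}{\lambda_1+\lambda_2}\ge\frac12\sqrt{\det Q_x}.
$$
It remains to take a realization with at least the expected number of zeros per period.
\end{proof}

\section{Proof of Theorem \ref{main3}}

\subsection{Exponential decay}
Every nonzero smooth function $h\in L^2(\R)$ satisfies, with some $T_0,\lambda>0$,
\begin{equation}\label{core}
\int_{-T_0}^{T_0}|A_vh-\gamma h|^2dt\ge\lambda(|v|^2+|\gamma|^2),\qquad v\in\R^2,\ \gamma\in\co.
\end{equation}
Otherwise the kernels of these quadratic forms, which decrease as $T_0$ grows, would have a common element $(v,\gamma)\ne0$. But $A_vh=\gamma h$ on $\R$ implies $|h(t)|=Ce^{at}$, which is impossible.

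\begin{lemma}\label{tail}
Let $h\in\Sch$ satisfy \eqref{core}, $\|h\|\le1$ and $\kappa_*(h)\le K$. Then, with an absolute constant $c>0$,
$$
\int_{2T\le|t|\le4T}|h|^2dt\le2^{1-c\lambda T/K}\qquad\text{for all integers }T\ge4T_0.
$$
\end{lemma}

\begin{proof}
Denote the integral by $I$, and assume that $I>0$. Let $E=\{t:{\rm dist}(t,6T\Z)\ge T\}$. For $|x|\le T/2$, the quantity $m(x)=\int_{E-x}|h|^2$ lies between $I$ and $1$. So there are $\eta>0$ and a set $X\subset[-T/2,T/2]$ with $|X|\ge T/\log_2(2/I)$ on which $\eta\le m\le2\eta$.

Apply Lemma \ref{rice} to $h$, with $\mu=1+\eta^{-1}\mathbf 1_E$ and $P=6T$. For $x\in X$ the measure $|h(t)|^2\mu(t+x)dt$ has total mass at most $3$. By \eqref{core}, both eigenvalues of $Q_x$ are at least $\lambda/3$. The same measure gives mass at least $\lambda$ to $\{|t|\le T/4\}$ and at least $1\ge\lambda$ to $\{|t|\ge T/2\}$. Every $\gamma\in\co$ is at distance at least $T/8$ from one of these two sets, so $Q_x(1,0)\ge\frac\lambda3(T/8)^2$. Thus $\sqrt{\det Q_x}\ge\lambda T/24$ on $X$, and $K\gtrsim\lambda T/\log_2(2/I)$.
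\end{proof}

\begin{lemma}\label{open}
If $g\in\Sch$ and $\kappa_*(g)<\infty$, then $\Omega(g)$ is open.
\end{lemma}

\begin{proof}
Lemma \ref{tail}, applied to multiples of $g$ and $\hat g$, shows that $\Omega$ contains $(\pm\eps,0)$ and $(0,\pm\eps)$ for small $\eps$. So $0\in{\rm int}\,\Omega$.

Let $u\in\Omega$, $u\ne0$. After a rotation, $u=(b,0)$. For $0\le s<1$ we have $su\in{\rm int}\,\Omega$, and the numbers $\kappa_*(g_{su})$ are bounded by Lemma \ref{trans}. As $s\to1$, the functions $g_{su}=e^{sbt}g$ converge to $g_u$ in $L^2$ and locally in $C^1$. So for $s$ close to $1$ they satisfy \eqref{core} with common constants. Applying Lemma \ref{tail} and letting $s\to1$, we find that $e^{\eps|t|}g_u\in L^2$ for some $\eps>0$. Hence $(1+\eps')u\in\Omega$ for some $\eps'>0$, and $u$ is an interior point.
\end{proof}

\subsection{A Monge--Amp\`ere inequality}
The next lemma is a standard part of Caffarelli's theory of sections, see \cite{gut}.

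\begin{lemma}\label{sect}
Let $\Sigma\subset\R^2$ be a bounded convex domain with $0\in\overline\Sigma$. Let $U$ be smooth and convex on $\overline\Sigma$, with $U=0$ on $\partial\Sigma$ and $\pi^{-2}\le\det D^2U\le\Lambda$. If $U(u)\le\frac12\min U$, then $(1+\eps)u\in\Sigma$, where $\eps>0$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
We show that $u+\eps(v-v')\in\Sigma$ for all $v,v'\in\overline\Sigma$. This assertion is affine invariant, and after an affine change of variables the bounds on the determinant are restored by multiplying $U$ by a constant. So by John's lemma we may assume that $B_1\subset\Sigma\subset B_2$. Comparison with $(|v|^2-1)/2\pi$ gives $\min U\le-1/2\pi$. Alexandrov's maximum principle \cite[Section 1.4]{gut} gives $U(u)^2\lesssim\Lambda\,{\rm dist}(u,\partial\Sigma)$. Hence ${\rm dist}(u,\partial\Sigma)\gtrsim1/\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
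By Lemmas \ref{schw} and \ref{open}, $g\in\Sch$ and $\Omega$ is open. Let $\Phi(u)$ be $\log\|g_u\|^2$ minus its first order Taylor polynomial at $0$, with $\Phi=\infty$ outside $\Omega$. By \eqref{lap}, $\Phi$ is smooth in $\Omega$ and lower semicontinuous in $\R^2$.

By \eqref{lap} and \eqref{shift}, $\|g_{u+v}\|=\|e^{A_v}g_u\|$. So the Hessian of $\Phi$ at $u$ is $4Q$, where $Q$ is the form $Q_x$ for the window $g_u$ and $\mu\equiv1$. In other words, $Q$ is the covariance matrix of time and frequency in the state $g_u$. The Robertson--Schr\"odinger uncertainty inequality $\det Q\ge(4\pi)^{-2}$ and Lemma \ref{rice} give
\begin{equation}\label{ma}
\pi^{-2}\le\det D^2\Phi(u)\le4\pi^{-2}\kappa_*(g_u)^2,\qquad u\in\Omega.
\end{equation}
In particular, $\Phi$ is strictly convex with minimum $\Phi(0)=0$, and the sets $\{\Phi\le t\}$ are compact subsets of $\Omega$.

Suppose that $\Omega\ne\R^2$. Then there are a linear functional $\ell$ with $\sup_\Omega\ell=1$ and a number $s>0$ such that $-su\in\Omega$ for all $u\in\Omega_+=\Omega\cap\{\ell>0\}$. This is clear if $\Omega$ is a strip or a half-plane. Otherwise $\Omega$ contains no line, and $\ell$ can be chosen so that $\Omega_+$ is bounded. By Lemma \ref{trans} and \eqref{ma}, $\det D^2\Phi$ is bounded in $\Omega_+$.

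For $t>0$ apply Lemma \ref{sect} to $U=\Phi-t\ell$ on $\Sigma=\{U<0\}\subset\Omega_+$. It shows that the minimum point $u_t$ of $U$ satisfies $(1+\eps)\ell(u_t)\le1$, with $\eps$ independent of $t$. On the other hand, $\ell(u_t)\ge\ell(v)-\Phi(v)/t$ for every $v\in\Omega$, so $\ell(u_t)\to1$ as $t\to\infty$. This contradiction proves that $\Omega=\R^2$.

Now Lemma \ref{trans} gives $\kappa_*(g_u)\le\kappa_*(g)$ for all $u$, so $\det D^2\Phi$ is bounded in $\R^2$. Lemma \ref{sect} with $U=\Phi-2\Phi(u)$ yields $\Phi((1+\eps)u)\le2\Phi(u)$. Therefore $\log\|g_u\|\le C(1+|u|)^p$ for some $p\ge2$. By \eqref{shift},
$$
|V_\phi g(z)|\le\|g_u\|\,e^{-u\cdot z+|u|^2/4\pi}.
$$
Taking $u$ of length $|z|^{1/p}$ in the direction of $z$, we obtain
\begin{equation}\label{class}
|V_\phi g(z)|\lesssim e^{-|z|^{1+\alpha}}\qquad\text{for some }\alpha>0.
\end{equation}
The inversion formula $g(\tau)=\iint V_\phi g(x,y)e^{2\pi iy\tau}\phi(\tau-x)\,dxdy$ now shows that $g$ is an entire function of finite order and that, with a smaller $\alpha\in(0,1)$,
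\begin{equation}\label{dec}
|g(t+is)|\lesssim e^{-|t|^{1+\alpha}}
\end{equation}
locally uniformly in $s$. The same applies to $\hat g$.
\end{proof}

\section{Proof of Theorem \ref{main2}}

We may assume that $\kappa(g)<\infty$. Then $g$ belongs to the class $\mathcal E$ of windows satisfying \eqref{class}. This class is preserved by time-frequency shifts, by $\ff_\theta$, and by all the maps $g\mapsto g_u$. By Lemma \ref{trans}, none of these operations increases $\kappa_*$. We will show that $\kappa_*(g)\ge5$ for every non-Gaussian $g\in\mathcal E$.

The plan is to arrange that $g(0)=0$ and to take $f$ supported on a sparse progression $L\Z$. Then $V_gf$ has zeros of density at least one between the lines $x=jL$. Near these lines it typically has zeros of density two. We double the latter number by cancelling one Fourier coefficient.

\subsection{Two lemmas}
Under a stronger decay assumption, the existence of complex zeros of a non-Gaussian function was observed in \cite{cerf}.

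\begin{lemma}\label{simple}
If $g\in\mathcal E$ is not a Gaussian, then after a time-frequency shift some $\ff_\theta g$ has a simple zero in $\co$.
\end{lemma}

\begin{proof}
The Bargmann transform of $g$ has a zero, since otherwise it would be the exponential of a quadratic polynomial and $g$ would be a Gaussian. So after a shift $g=\sum_{n\ge k}c_nh_n$ with $k\ge1$ and $c_k\ne0$. Cauchy's estimates for the Bargmann transform and \eqref{class} give $|c_n|\lesssim e^{-n^\beta}$ with some $\beta>1/2$. Also $|h_n(\tau)|\lesssim e^{C\sqrt n}$ on each compact subset of $\co$. Hence
$$
U(\tau,\theta)=\ff_\theta g(\tau)=\sum_{n\ge k}c_ne^{in\theta}h_n(\tau)
$$
is smooth, is entire in $\tau$, and satisfies $-i\partial_\theta U=-\frac1{4\pi}\partial_\tau^2U+(\pi\tau^2-\frac12)U$. By Jensen's inequality,
$$
\frac1{2\pi}\int_0^{2\pi}\log|e^{\pi\tau^2}U(\tau,\theta)|\,d\theta\ge\log|c_ke^{\pi\tau^2}h_k(\tau)|\to+\infty,\qquad|\tau|\to\infty.
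$$
If $U$ had no zeros, the left-hand side would be harmonic in $\co$, which is impossible by the minimum principle.

Take a zero $(\tau_0,\theta_0)$ of $U$ whose multiplicity $m$ in $\tau$ is the least possible, and suppose that $m\ge2$. For $\theta$ near $\theta_0$, the $m$ zeros near $\tau_0$ must coincide. Their common position $\tau(\theta)$ is a simple zero of $\partial_\tau^{m-1}U$, so it is smooth in $\theta$. Differentiating the identity $\partial_\tau^{m-2}U(\tau(\theta),\theta)=0$, we get $\partial_\theta\partial_\tau^{m-2}U=0$ at $(\tau_0,\theta_0)$. The differential equation then gives $\partial_\tau^mU=0$ there, a contradiction.
\end{proof}

After a real and an imaginary translation we may therefore assume that
$$
g\in\mathcal E,\qquad g(0)=0,\qquad g'(0)=1.
$$

The second lemma is a quantitative case of the Sturm--Hurwitz theorem. We say that a real continuous function on the circle {\it has four sign changes} if it takes strictly alternating signs at some four cyclically ordered points.

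\begin{lemma}\label{sturm}
If $\psi$ does not have four sign changes, then $|\hat\psi(k)|\le k^2(|\hat\psi(0)|+|\hat\psi(1)|)$ for all $k\ne0$.
\end{lemma}

\begin{proof}
After a rotation, $\psi(\theta)(\cos\theta-\cos\beta)\ge0$ for some $\beta\in[0,\pi]$. The Fourier coefficients of a nonnegative function are bounded by its mean. So, with $A=|\hat\psi(0)|+|\hat\psi(1)|$,
$$
|\hat\psi(k+1)-2\cos\beta\,\hat\psi(k)+\hat\psi(k-1)|\le2A.
$$
Solving this recurrence and using $|\sin j\beta/\sin\beta|\le j$, we get $|\hat\psi(k)|\le kA+2A\sum_{j<k}j=k^2A$ for $k\ge1$. Negative $k$ follow by conjugation.
\end{proof}

\subsection{Sparse progressions}
Since $g$ has finite order, the usual estimates of its Hadamard product away from the zeros provide $B>1$ and a set $E\subset\R$ of finite measure such that, for all large real $t\notin E$,
$$
|g(t)|\ge e^{-|t|^B},\qquad|g'(\tau)/g(\tau)|\le|t|^B\quad\text{for }|\tau-t|\le|t|^{-B}.
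$$
By \eqref{aver} there are arbitrarily large $L$ such that $kL\notin E$ for all integers $k\ne0$. Fix an odd integer $M\ge5$, and then take such an $L$ sufficiently large. The implied constants below do not depend on $L$. Put
$$
\eta=e^{-L},\qquad K=L^{B/\alpha},\qquad a_k=g(kL),\qquad\sigma_J(r)=\sum_{k\in J}|a_k|r^k,
$$
where $\alpha\in(0,1)$ is as in \eqref{dec}, and $J$ is either $\Z\setminus\{0\}$ or a nonzero residue class modulo $M$. In the first case we simply write $\sigma$.

Let $|\tau|\le2\eta$ and $|\log r|\le L^B$. For $0<|k|\le K$ we have $g(kL+\tau)=a_k(1+O(\eta^{1/2}))$. For $|k|>K$, \eqref{dec} gives $|g(kL+\tau)|r^k\le e^{-|k|}$. These terms add up to $O(e^{-K})$, which is $o(\eta\,\sigma_J(r))$, because $J$ contains an index with $|k|\le M$ and so $\sigma_J(r)\ge e^{-(M^B+M)L^B}$. Consequently
\begin{equation}\label{est}
\sum_{k\in J}|g(kL+\tau)-a_k|r^k\lesssim\eta^{1/2}\sigma_J(r),\qquad\max_{k\in J,\,|k|\le K}|a_k|r^k\ge\frac{\sigma_J(r)}{3K}.
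\end{equation}

Call $r$ {\it admissible} if $|\log r|<L^B$ and $\sigma(r)<\eta^2$. This is an open condition. By \eqref{dec}, $\sigma(1)\le\eta^3$, so $r=1$ is admissible. Let $|q|=1$, and let $(c_k)$ be an $M$-periodic sequence with $1\le c_k\le2$. Consider the holomorphic functions
$$
Z_j(\tau,\zeta)=\sum_{k\in\Z}c_{j+k}\,q^{k^2}\zeta^kg(\tau+kL),\qquad\tau\in\co,\ \zeta\ne0.
$$
If $r=|\zeta|$ is admissible and $|\tau|\le2\eta$, then $Z_j=c_jg(\tau)+O(\sigma(r))$ by \eqref{est}. By Rouch\'e's theorem, $Z_j(\cdot,\zeta)$ has exactly one zero $\xi_j(\zeta)$ in this disc, and $\xi_j(\zeta)=O(\sigma(r))$. By Cauchy's estimate, $\partial_\tau Z_j=c_j+O(\eta)$ at this zero. Hence $\xi_j$ depends analytically on $\zeta$, $q$ and $(c_k)$.

\begin{lemma}\label{count}
Let $r$ be admissible and $a\in\R$. If the function $\theta\mapsto\ima\xi_j(re^{i\theta})-a$ has four sign changes for $m\ge1$ residues $j$ modulo $M$, then $\kappa_*(g)\ge1+4m/M$.
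\end{lemma}

\begin{proof}
The hypothesis is open in $(a,r)$, and it implies that $a=O(\eta^2)$. By Sard's theorem we may assume that each complex curve $\{Z_j=0\}$ meets $\{\ima\tau=a,\ |\zeta|=r\}$ in a discrete set. Put
$$
h(t)=r^{t/L}g(t+ia),\qquad f=\sum_kc_k\bar q^{\,k^2}\delta_{kL}.
$$
Then $\kappa_*(g)\ge\kappa_*(h)$, and
$$
\overline{V_hf(jL-x,y)}=q^{j^2}e^{2\pi ijLy}\,r^{x/L}\,Z_j\big(x+ia,\ rq^{2j}e^{2\pi iLy}\big).
$$
So the zeros of $V_hf$ are isolated. Up to unimodular factors, $V_hf$ is periodic with respect to a lattice generated by $(0,1/L)$ and a vector $(ML,y_0)$. This lattice has covolume $M$.

For $x=\pm\eta$ the term $k=0$ dominates in $Z_j$. So $\overline{V_hf}(jL\pm\eta,\cdot)$ has winding number $j$ on $[0,1/L]$. Hence the strip between the vertical lines through $jL+\eta$ and $(j+1)L-\eta$ contains at least one zero of nonzero index per period $1/L$.

For $|x|\le\eta$, the function $Z_j(x+ia,re^{i\theta})$ is a nonvanishing multiple of
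$$
\big(x-\rea\xi_j(re^{i\theta})\big)+i\big(a-\ima\xi_j(re^{i\theta})\big).
$$
Every point at which the imaginary part changes sign gives a zero of index $\pm1$. Altogether there are at least $M+4m$ zeros of nonzero index modulo the lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
First let $c_k\equiv1$, so that all $\xi_j$ are equal to one function $\xi$. Since $g(\xi)=\xi+O(\xi^2)$, the equation $Z_0(\xi,\zeta)=0$ and \eqref{est} give
$$
\xi(\zeta)=-\sum_{k\ne0}q^{k^2}a_k\zeta^k+O(\eta^{1/2}\sigma(r))
$$
for admissible $r=|\zeta|$. Let $a$ be the mean value of $\ima\xi(re^{i\theta})$, and put $\psi(\theta)=\ima\xi(re^{i\theta})-a$. Then $\hat\psi(0)=0$ and
\begin{equation}\label{four}
-2i\hat\psi(k)=q^{k^2}a_kr^k-\overline{q^{k^2}a_{-k}}\,r^{-k}+O(\eta^{1/2}\sigma(r)),\qquad k\ne0.
\end{equation}
Put $s(r)=|a_1|r+|a_{-1}|/r$.

\smallskip
{\it Case 1: $s(r)\le\eta^{1/4}\sigma(r)$ for some admissible $r$.} Then $|\hat\psi(1)|\lesssim\eta^{1/4}\sigma(r)$ for all $q$. Take $k$ at which the maximum in \eqref{est} is attained, and choose $q$ so that the moduli of the two main terms in \eqref{four} add up. Then $|\hat\psi(k)|\gtrsim\sigma(r)/K$ and $|k|\le K$. Since $K^3\eta^{1/4}\to0$ as $L\to\infty$, Lemma \ref{sturm} shows that $\psi$ has four sign changes. Lemma \ref{count} with $m=M$ gives $\kappa_*(g)\ge5$.

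\smallskip
{\it Case 2: $\sigma(r)<\eta^{-1/4}s(r)$ for all admissible $r$.} The function $s$ has its minimum at $r_*=|a_{-1}/a_1|^{1/2}$, and $|\log r_*|\le L^B/2$. Let $I$ be the smallest interval containing $1$, $r_*/2$ and $2r_*$. On $I$ we have $s\le2s(1)\le2\eta^3$. So each admissible $r\in I$ satisfies $\sigma(r)<\eta^2/2$, and by continuity all points of $I$ are admissible. By \eqref{four},
$$
-2i\hat\psi(1)=qa_1r-\overline{qa_{-1}}/r+O(\eta^{1/4}s(r)),\qquad r\in I.
$$
As $q$ runs over the unit circle, this expression has winding number $1$ for $r=2r_*$ and $-1$ for $r=r_*/2$. Hence $\hat\psi(1)=0$ for some $q$ and some $r\in I$, which we now fix. If $\psi\not\equiv0$, then $\psi$ has four sign changes by Lemma \ref{sturm}, and again $\kappa_*(g)\ge5$.

It remains to consider the possibility that $\psi\equiv0$. Put $c_k=1+\eps$ for $k\in M\Z$, and $c_k=1$ otherwise. Let $j\not\equiv0,\pm1\pmod M$ and $J=-j+M\Z$. Differentiating the equation $Z_j(\xi_j,\zeta)=0$ and using \eqref{est}, we find that
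$$
\partial_\eps\xi_j(\zeta)\big|_{\eps=0}=-\sum_{k\in J}q^{k^2}a_k\zeta^k+O(\eta^{1/2}\sigma_J(r)),\qquad\zeta=re^{i\theta}.
$$
Let $\psi_j(\theta)$ be the imaginary part of the left-hand side. The class $J$ does not contain $0$ or $\pm1$, and it is disjoint from $-J$ because $M$ is odd. Therefore
$$
|\hat\psi_j(0)|+|\hat\psi_j(1)|\lesssim\eta^{1/2}\sigma_J(r),\qquad\max_{0<|k|\le K}|\hat\psi_j(k)|\gtrsim\sigma_J(r)/K.
$$
By Lemma \ref{sturm}, $\psi_j$ has four sign changes. For small $\eps>0$ the same is true of $\ima\xi_j-a=\eps\psi_j+o(\eps)$. Lemma \ref{count} with $m=M-3$ gives $\kappa_*(g)\ge5-12/M$.

\smallskip
In every case $\kappa_*(g)\ge5-12/M$, and $M$ can be taken arbitrarily large. Hence $\kappa\ge\kappa_*\ge5$ for the original window.
\end{proof}

\end{document}
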